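\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\st}[1]{{}^{*}\!#1}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}
\baselineskip 15pt
\parindent=0mm
\parskip=2mm

\title[Multiple mixing for nilpotent groups of automorphisms]
{Mixing of all orders for nilpotent groups \\ of automorphisms of compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

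\begin{abstract}
Let a countable group $\Gamma$ act by automorphisms on a compact connected group $X$. For $\Gamma=\Z^d$, Schmidt and Ward deduced from the $S$-unit theorem that mixing implies mixing of all orders. Does this survive when the automorphisms do not commute, for instance when $\Gamma$ is the discrete Heisenberg group?

We prove that it does for every group of polynomial growth, and for every torsion-free nilpotent group of finite rank. On any compact abelian group, an algebraic action of such a group is mixing of all orders as soon as its abelian subgroups are. Conversely, a finitely generated metabelian group which is not of polynomial growth has a mixing action on a compact connected abelian group which is not mixing of order 4. The cumulant method then gives central limit theorems over F\o{}lner sets and along random walks.
\end{abstract}

\maketitle
\tableofcontents

\section*{\bf Introduction}

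Let $\Gamma$ be a countable group of measure preserving transformations of a probability space $(X,\mu)$, and put $\gamma f=f\circ\gamma^{-1}$. The action is {\it mixing of order $r$} if, for bounded functions $f_1,\dots,f_r$,
$$\int (\gamma_1f_1)\cdots(\gamma_rf_r)\,d\mu\ \longrightarrow\ \prod_{i=1}^r\int f_i\,d\mu$$
when all the $\gamma_i^{-1}\gamma_j$, $i\ne j$, leave the finite subsets of $\Gamma$. Mixing means mixing of order 2. The question whether mixing implies mixing of all orders goes back to Rokhlin \cite{Ro49}, who answered it positively for an automorphism of a compact abelian group. For $\Z^2$-actions by automorphisms of a totally disconnected group the answer is negative (Ledrappier \cite{Le78}). For $\Z^d$-actions by automorphisms of a {\it connected} compact abelian group it is positive. This is the theorem of Schmidt and Ward \cite{ScWa93}, which rests on the finiteness theorem for $S$-unit equations.

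The extensions of that theorem known to us concern commuting automorphisms: the actions of $\Q^d$ defined by a prime ideal (Miles and Ward \cite{MiWa06}), and $\Z^d$-actions on nilmanifolds (Gorodnik and Spatzier \cite{GoSp15}). The theorem fails for the multiplicative group of $\Q$ \cite{MiWa06} and for free groups (Bergelson and Gorodnik \cite{BeGo07}). The nilpotent groups are the first case left between these results. The survey of Lind and Schmidt \cite{LiSc15} shows how much of the commutative theory is missing already for the discrete Heisenberg group, and as far as we know the question was open for this group. Two general criteria are available, but neither decides it. Completely positive entropy implies mixing of all orders \cite{RuWe00}, but many mixing algebraic actions have zero entropy. The theorem of Mozes \cite{Mo92} needs a connected acting group.

We work with the class $\mathcal N$ of countable groups having a subgroup of finite index which is torsion-free, nilpotent and of finite rank. It contains the finitely generated virtually nilpotent groups, that is, all groups of polynomial growth \cite{Gr81}. It also contains every group of unitriangular matrices over $\Q$.

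The main result (Theorem \ref{main}) is that {\it every mixing action of a group in $\mathcal N$ by automorphisms of a compact connected group is mixing of all orders.} It comes from a statement which does not require connectedness (Theorem \ref{reduction}): an action of a group in $\mathcal N$ by automorphisms of a compact abelian group is mixing of all orders if and only if each abelian subgroup acts in this way. For example, Ledrappier's three-dot system becomes mixing of all orders when $\Z^2$ is replaced by the Heisenberg group, although its entropy is still zero.

The hypothesis on $\Gamma$ is necessary in two natural classes (Theorem \ref{converse}). A torsion-free nilpotent group satisfies the Schmidt--Ward theorem if and only if its rank is finite. A finitely generated metabelian group satisfies it if and only if its growth is polynomial. In particular the theorem fails for a polycyclic group $\Z^2\rtimes\Z$.

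Our starting point is the method of Cohen and Conze \cite{CoCo17} for commuting automorphisms. There the $S$-unit theorem forbids linear relations between distant translates of characters, so the cumulants of a trigonometric polynomial have finite support, and a central limit theorem (CLT) follows for general summation sequences. We express this absence of relations as the injectivity of one map between modules over an ultrapower of $\Gamma$. The $S$-unit theorem gives injectivity along the centre, and we propagate it up the central series.

The plan is as follows. Section \ref{prelim} contains the criterion for mixing of all orders and some lemmas on induced modules. Commuting automorphisms are treated in Section \ref{abelian}. The main theorems are proved in Section \ref{nilp}, with examples. Section \ref{fail} gives the counterexamples. In Section \ref{clt} we apply the results to the CLT. The facts on cumulants which are used there are collected in an appendix.

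Let us finally indicate the origin of the tools. Choosing an element of minimal support is a classical device in the theory of group rings (see \cite{Pa77}), and the restriction of an induced module is decomposed as in Mackey's formula. The group theory in Section \ref{fail} follows Milnor \cite{Mi68}. The use of cumulants for automorphisms is due to Leonov \cite{Leo60}; see \cite{BjGo20} for general groups under an exponential mixing hypothesis, which we do not make.

\section{\bf Algebraic actions and induced modules}\label{prelim}

\subsection{\bf Mixing and the dual module}

Compact groups are assumed metrizable and carry their Haar probability measure. An action of $\Gamma$ by automorphisms of a compact abelian group $X$ is the same thing as a countable left $\Z\Gamma$-module $M=\hat X$, written additively. The group $X$ is connected if and only if $M$ is torsion-free as an abelian group.

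\begin{defn}\label{defmix}
A sequence $(\gamma_{1,n},\dots,\gamma_{r,n})_{n\ge1}$ in $\Gamma^r$ is {\it divergent} if, for all $i\ne j$, the sequence $\gamma_{i,n}^{-1}\gamma_{j,n}$ eventually leaves every finite set. A $\Gamma$-module $M$, countable or not, is {\it mixing of order $r$} if there is no relation
\begin{equation}\label{rel}
\gamma_{1,n}m_1+\dots+\gamma_{r,n}m_r=0,\qquad \forall n\ge1,
\end{equation}
with a divergent sequence and with $m_1,\dots,m_r\in M$ not all zero.
\end{defn}

Testing on characters shows that the action on $X$ is mixing of order $r$ if and only if $\hat X$ is. A module is mixing if and only if each nonzero element has a finite stabilizer. Mixing of order $r$ passes to submodules, to direct sums, and to the restriction to a subgroup. It can be checked on finitely generated submodules.

For groups $H\le G$ and an $H$-module $V$, the induced module is
$$\Ind_H^GV=\Z G\otimes_{\Z H}V=\bigoplus_{gH\in G/H}g\otimes V.$$
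The {\it support} of an element is the finite set of cosets where its component is nonzero. Induction is exact and transitive.

\subsection{\bf A criterion for mixing of all orders}

Fix a nonprincipal ultrafilter on $\N$. The words ``for almost all $n$'' refer to this ultrafilter. For a set $E$, let $\st E$ be the set of sequences in $E$ modulo equality for almost all $n$. We identify $E$ with the constant sequences.

Then $\st\Gamma$ is a group, and $\st M$ is a $\st\Gamma$-module for every $\Gamma$-module $M$. If $H\le\Gamma$, we have $\st H\cap\Gamma=H$. Consider the homomorphism of $\st\Gamma$-modules
$$\Phi_M:\ \Ind_\Gamma^{\st\Gamma}M\longrightarrow\st M,\qquad g\otimes m\mapsto gm.$$

\begin{lem}\label{crit}
$M$ is mixing of all orders if and only if $\Phi_M$ is injective.
\end{lem}

\begin{proof}
A relation (\ref{rel}) defines elements $g_i=(\gamma_{i,n})_n$ of $\st\Gamma$. By divergence they lie in distinct cosets $g_i\Gamma$. Hence $\sum g_i\otimes m_i$ is a nonzero element of the kernel.

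Conversely, let $\sum g_i\otimes m_i$ be in the kernel, with distinct cosets $g_i\Gamma$, nonzero $m_i$, and $g_i=(\gamma_{i,n})_n$. Let $F\subset\Gamma$ be finite. For almost all $n$ we have $\sum\gamma_{i,n}m_i=0$ and $\gamma_{i,n}^{-1}\gamma_{j,n}\notin F$ for $i\ne j$. Choosing one such $n$ for each term of an exhaustion of $\Gamma$ by finite sets, we get a relation (\ref{rel}).
\end{proof}

\begin{lem}\label{perm}
Let $H\le\Gamma$.

a) A $\Gamma$-module $M$ is mixing of all orders for $H$ if and only if $\Phi_M$ is injective on $\sum_{g\in\st H}g\otimes M$. If $H$ has finite index, this is equivalent to mixing of all orders for $\Gamma$.

b) If an $H$-module $W$ is mixing (resp.\ mixing of all orders), then so is the $\Gamma$-module $\Ind_H^\Gamma W$.
\end{lem}

\begin{proof}
a) Since $\st H\cap\Gamma=H$, the sum in question is $\Ind_H^{\st H}M$, and Lemma \ref{crit} applies to $H$. If $H$ has finite index, then $\st\Gamma=\st H\cdot\Gamma$, so this sum is the whole induced module.

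b) Put $V=\Ind_H^\Gamma W$. The stabilizer of a nonzero element of $V$ permutes its support. So it has a subgroup of finite index which fixes a nonzero component $\gamma\otimes w$. This subgroup is conjugate to a subgroup of the stabilizer of $w$ in $H$, which gives the assertion on mixing.

Suppose now that $\Phi_W$ is injective. We have
$$\Ind_\Gamma^{\st\Gamma}V=\bigoplus_{g\,\st H\in\st\Gamma/\st H}g\otimes\Ind_H^{\st H}W,$$
and $\Phi_V$ maps the summand of index $g$ injectively into $g\cdot\st W\subset\st V$. It remains to see that the sum of the subgroups $g\cdot\st W$ is direct. Let $\sum g_iw_i=0$, with $w_i\in\st W$ and distinct cosets $g_i\,\st H$. For almost all $n$, the $n$-th coordinates of the $g_i$ lie in distinct cosets of $H$, so the $n$-th coordinates of the $w_i$ vanish. Thus all the $w_i$ are zero.
\end{proof}

\subsection{\bf Subnormal subgroups}

A subgroup $H\le G$ is {\it subnormal} if there is a finite chain $H=H_0\lhd H_1\lhd\dots\lhd H_s=G$. A submodule is {\it essential} if it meets every nonzero submodule nontrivially.

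\begin{lem}\label{subnormal}
Let $H$ be subnormal in $G$ and let $V$ be an $H$-module.

a) If $V'$ is essential in $V$, then $\Ind_H^GV'$ is essential in $\Ind_H^GV$.

b) Every nonzero $G$-submodule $U$ of $\Ind_H^GV$ contains a nonzero $H$-submodule which is isomorphic to a submodule of $V$.
\end{lem}

\begin{proof}
By transitivity of induction and by induction on the length of the chain, we may assume $H$ normal. Then each $g\otimes V$ is an $H$-submodule.

a) The $H$-submodule $g\otimes V'$ is essential in $g\otimes V$. Let $u\ne0$, and suppose that one of its components is not in the corresponding $g\otimes V'$. Multiply $u$ by an element of $\Z H$ which sends this component to a nonzero element of $g\otimes V'$. The result is nonzero and has fewer components of this kind. After finitely many steps we reach a nonzero element of $\Ind_H^GV'$.

b) Choose $u\in U$, $u\ne0$, with support of minimal cardinality. After a translation by an element of $G$, this support contains the coset $H$. The support of any element of $\Z H\,u$ is contained in that of $u$. By minimality it is either empty or equal to it. Therefore the projection on $1\otimes V$ is injective on $\Z H\,u$.
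\end{proof}

Suppose that $\Gamma$ is nilpotent, with upper central series $1=Z_0\le Z_1\le\dots\le Z_c=\Gamma$. The subgroups $\st Z_j$ are normal in $\st\Gamma$. Put $G_j=\Gamma\cdot\st Z_j$. Since $[\st\Gamma,\st Z_{j+1}]\subset\st Z_j$, we obtain a chain
\begin{equation}\label{chain}
\Gamma=G_0\lhd G_1\lhd\dots\lhd G_c=\st\Gamma .
\end{equation}

\begin{prop}\label{local}
Let $\Gamma$ be nilpotent and let $M$ be a $\Gamma$-module. Suppose that every nonzero submodule of $M$ contains a nonzero submodule which is mixing of all orders. Then $M$ is mixing of all orders.
\end{prop}

\begin{proof}
By Zorn's lemma, take a maximal family of nonzero submodules which are mixing of all orders and whose sum $M'$ is direct. Then $M'$ is mixing of all orders. It is essential in $M$, by the hypothesis and by maximality.

The kernel of $\Phi_M$ is a $\st\Gamma$-submodule. Its intersection with $\Ind_\Gamma^{\st\Gamma}M'$ is $\ker\Phi_{M'}=0$. By (\ref{chain}) and Lemma \ref{subnormal}.a, this kernel is zero.
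\end{proof}

\section{\bf Commuting automorphisms and $S$-unit equations}\label{abelian}

The only Diophantine result that we use is the following one. The rank of an abelian group $A$ is the dimension of $A\otimes\Q$.

\begin{thm}[{\cite[Theorem 1.1]{ESS02}}]\label{sunit}
Let $K$ be an algebraically closed field of characteristic zero, let $\Lambda\le K^\times$ be a subgroup of finite rank, and let $c_1,\dots,c_k\in K^\times$. The equation $c_1u_1+\dots+c_ku_k=1$ has only finitely many solutions in $\Lambda^k$ for which no nonempty subsum of the left hand side vanishes.
\end{thm}

The next statement is due to Schmidt and Ward \cite{ScWa93} for $A=\Z^d$, and to Miles and Ward \cite{MiWa06} for $A=\Q^d$ and prime modules. Proposition \ref{local} allows us to remove the restriction on the module.

\begin{prop}\label{abprop}
Let $A$ be a torsion-free abelian group of finite rank. A mixing $A$-module $M$ which is torsion-free as an abelian group is mixing of all orders.
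\end{prop}

\begin{proof}
Let $L\ne0$ be a submodule of $M$. By Proposition \ref{local}, it is enough to find $m\in L$, $m\ne0$, such that the submodule $B=\Q[A]\,m$ of $L\otimes\Q$ is mixing of all orders.

Fix a finitely generated subgroup $A_0$ such that $A/A_0$ is a torsion group. The ring $\Q[A_0]$ is Noetherian. Among the annihilators in $\Q[A_0]$ of the nonzero elements of $L\otimes\Q$, choose a maximal one, $\mathfrak p$. It is a prime ideal. After clearing a denominator, it is the annihilator of some $m\in L$. By commutativity and maximality, every nonzero element of $B=\Q[A]\,m$ has annihilator $\mathfrak p$.

We view $B$ as a quotient ring of $\Q[A]$. It is torsion-free over the domain $D=\Q[A_0]/\mathfrak p$. So it embeds in $B_K=B\otimes_DK$, where $K$ is the field of fractions of $D$.

The $K$-algebra $B_K$ is generated by the images of the elements of $A$. Each of them is a root of a separable polynomial $T^k-c$, with $c\in K^\times$. Hence $B_K$ is a union of finite products of finite extensions of $K$. In particular it is reduced and algebraic over $K$. For every $b\ne0$ in $B$, there is therefore a homomorphism of $K$-algebras $\chi:B_K\to\overline K$ with $\chi(b)\ne0$.

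Any such $\chi$ induces an injective homomorphism $A\to\overline K^{\,\times}$. Indeed, suppose $\chi(a)=1$, and take $k\ge1$ with $a^k\in A_0$. Then $a^k-1\in\mathfrak p$, so $a^k$ fixes $m$. The stabilizer of $m$ is finite and $A$ is torsion-free, so $a=1$.

Suppose that $\sum_i\gamma_{i,n}b_i=0$ is a relation (\ref{rel}) in $B$. Choose $\chi$ which does not vanish on all the $b_i$. Apply it to the relation, and discard the terms with $\chi(b_i)=0$. For each $n$, take a minimal nonempty vanishing subsum. Along a subsequence its set of indices $I$ is constant, and $|I|\ge2$. Fix $j\in I$. Then
$$\sum_{i\in I\setminus\{j\}}\frac{-\chi(b_i)}{\chi(b_j)}\,\chi(\gamma_{j,n}^{-1}\gamma_{i,n})=1,$$
with no vanishing subsum. By Theorem \ref{sunit} with $\Lambda=\chi(A)$, and by the injectivity of $\chi$, the elements $\gamma_{j,n}^{-1}\gamma_{i,n}$, $i\in I$, stay in a finite set along the subsequence. This contradicts divergence.
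\end{proof}

\section{\bf Nilpotent groups of automorphisms}\label{nilp}

\subsection{\bf Reduction to abelian subgroups}

The rank (or Hirsch length) $\rk\Gamma$ of a nilpotent group is the sum of the ranks of the factors of a central series. We recall two standard facts on a torsion-free nilpotent group $\Gamma$ of finite rank (see \cite[Chapter 2]{LeRo04}).

- Roots are unique: if $\gamma^k=\delta^k$ with $k\ge1$, then $\gamma=\delta$.

- A subgroup $\Delta$ satisfies $\rk\Delta\le\rk\Gamma$. In case of equality, $\Delta$ has a finitely generated subgroup which contains a positive power of every element of $\Gamma$.

We keep the notation (\ref{chain}). Thus $Z_1$ is the centre of $\Gamma$ and $G_1=\Gamma\cdot\st Z_1$.

\begin{lem}\label{drop}
Let $\Gamma$ be torsion-free, nilpotent and of finite rank. If $g\in\st\Gamma\setminus G_1$, the group $\Delta_g=\Gamma\cap g\Gamma g^{-1}$ satisfies $\rk\Delta_g<\rk\Gamma$.
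\end{lem}

\begin{proof}
Suppose that the ranks are equal. Choose $\delta_1,\dots,\delta_k\in\Delta_g$ generating a subgroup which contains a positive power of each element of $\Gamma$. An element of $\Gamma$ which commutes with all the $\delta_i$ commutes with a positive power of every element of $\Gamma$. By uniqueness of roots, it belongs to $Z_1$.

Write $g=(\gamma_n)_n$. The elements $\delta_i'=g^{-1}\delta_ig$ belong to $\Gamma$. For almost all $n$ we have $\gamma_n^{-1}\delta_i\gamma_n=\delta_i'$ for $i=1,\dots,k$. Fix one such index $n_0$. Then, for almost all $n$, the element $\gamma_n\gamma_{n_0}^{-1}$ commutes with all the $\delta_i$, so it lies in $Z_1$. This gives $g\in\st Z_1\,\gamma_{n_0}\subset G_1$, a contradiction.
\end{proof}

\begin{thm}\label{reduction}
Let $\Gamma\in\mathcal N$ act by automorphisms on a compact abelian group. The action is mixing of all orders if and only if its restriction to every abelian subgroup of $\Gamma$ is mixing of all orders.
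\end{thm}

\begin{proof}
Necessity is clear. For sufficiency, Lemma \ref{perm}.a allows us to assume that $\Gamma$ is torsion-free and nilpotent of finite rank. We argue by induction on $\rk\Gamma$, the abelian case being trivial.

Let $M$ be the dual module. By the induction hypothesis, every subgroup of $\Gamma$ of smaller rank acts on $M$, and on its submodules, with mixing of all orders. Let $L\ne0$ be a submodule of $M$. By Proposition \ref{local}, it suffices to show that $L$ has a nonzero submodule which is mixing of all orders. We may suppose that $L$ itself is not mixing of all orders, so that $\Phi_L$ is not injective.

Put $V_j=\Ind_\Gamma^{G_j}L$. These are increasing subgroups of $V_c=\Ind_\Gamma^{\st\Gamma}L$.

{\it 1) The first level at which a relation appears.} The centre $Z_1$ is abelian, so it acts with mixing of all orders. By Lemma \ref{perm}.a, $\Phi_L$ is injective on $V_1$. Let $j$ be the largest index such that $\Phi_L$ is injective on $V_j$. Then $1\le j<c$. The kernel $\mathcal K$ of $\Phi_L$ on
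\begin{equation}\label{decomp}
V_{j+1}=\bigoplus_{gG_j\in G_{j+1}/G_j}gV_j
\end{equation}
is a nonzero $G_{j+1}$-submodule. Since $G_j\lhd G_{j+1}$, each summand $gV_j$ is a $G_j$-module.

{\it 2) Two summands have a submodule in common.} Choose $u\in\mathcal K$, $u\ne0$, with the least possible number of nonzero components in (\ref{decomp}). After translating $u$ by an element of $G_{j+1}$, its component in $V_j$ is nonzero. As $\mathcal K\cap V_j=0$, it has another nonzero component, in some $gV_j$ with $g\notin G_j$.

Let $U=\Z G_j\,u\subset\mathcal K$. By minimality, every nonzero element of $U$ has nonzero components in exactly the same summands as $u$. Hence both projections $U\to V_j$ and $U\to gV_j$ are injective homomorphisms of $G_j$-modules.

The group $\Gamma$ is subnormal in $G_j$. Apply Lemma \ref{subnormal}.b to the image of $U$ in $V_j$. It shows that $U$ contains a $\Gamma$-submodule isomorphic to a nonzero submodule $L_0$ of $L$. By the second projection,
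\begin{equation}\label{embed}
L_0\ \text{ embeds in }\ gV_j\ \text{ as a $\Gamma$-module.}
\end{equation}

{\it 3) The $\Gamma$-module $gV_j$ is mixing of all orders.} This module is the direct sum of the groups $h\otimes L$, over the cosets $h\Gamma\subset gG_j$. The group $\Gamma$ permutes these cosets, and the stabilizer of $h\Gamma$ is $\Delta_h=\Gamma\cap h\Gamma h^{-1}$. Grouping the summands by orbits, we get an isomorphism of $\Gamma$-modules
\begin{equation}\label{mackey}
gV_j\simeq\bigoplus_h\Ind_{\Delta_h}^\Gamma(h\otimes L),
\end{equation}
where $h$ runs over representatives of the double cosets $\Gamma h\Gamma\subset gG_j$.

None of these $h$ belongs to $G_j$, and $G_j\supset G_1$. By Lemma \ref{drop}, $\rk\Delta_h<\rk\Gamma$. An element $\delta\in\Delta_h$ acts on $h\otimes L$ as $h^{-1}\delta h$ acts on $L$. The group $h^{-1}\Delta_hh$ is a subgroup of $\Gamma$ isomorphic to $\Delta_h$, so its rank is less than $\rk\Gamma$. By the induction hypothesis it acts on $L$ with mixing of all orders.

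Thus the $\Delta_h$-module $h\otimes L$ is mixing of all orders. By Lemma \ref{perm}.b, so is each summand of (\ref{mackey}), hence also $gV_j$.

By (\ref{embed}), $L_0$ is mixing of all orders. This completes the induction.
\end{proof}

\subsection{\bf Compact connected groups}

\begin{thm}\label{main}
Let $\Gamma\in\mathcal N$; for instance, let $\Gamma$ be a finitely generated group of polynomial growth. Every mixing action of $\Gamma$ by automorphisms of a compact connected group $X$ is mixing of all orders.
\end{thm}

\begin{proof}
Suppose first that $X$ is abelian. By Lemma \ref{perm}.a we may assume $\Gamma$ torsion-free and nilpotent of finite rank. Its abelian subgroups are torsion-free, have finite rank, and are mixing on $\hat X$. Proposition \ref{abprop} and Theorem \ref{reduction} give the result.

For a general $X$, we use the structure theorem for compact connected groups \cite[Chapter 9]{HoMo}. Let $C$ be the identity component of the centre of $X$, and let $X'$ be the commutator subgroup. Then $X=CX'$, and $C\cap X'$ is totally disconnected. Moreover $X'$ is the quotient of a product $S=\prod_{j\in J}S_j$ of simply connected simple compact Lie groups by a central subgroup, and $X/Z(X)=\prod_jS_j/Z(S_j)$.

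An automorphism of $X$ permutes the factors of the last product and lifts uniquely to $S$. Therefore the action on $X$ is a factor of the product action on $C\times S$. It is enough to show that the actions on $C$ and on $S$ are mixing of all orders.

The group $X/X'=C/(C\cap X')$ is a factor of $X$, so its dual module is mixing. The quotient of $\hat C$ by this module is the dual of $C\cap X'$, which is a torsion group. As $\hat C$ is torsion-free, every nonzero element of $\hat C$ has a nonzero multiple in a mixing submodule. So $\hat C$ is mixing, and the abelian case applies to $C$.

For $j\in J$, the character of the adjoint representation of $S_j$ defines a nonconstant continuous function on $X$. This function is invariant under the stabilizer of $j$ in $\Gamma$, so that stabilizer is finite, by mixing. Let $f_1,\dots,f_r$ be bounded functions on $S$ depending on finitely many coordinates. Along a divergent sequence, the functions $\gamma_{i,n}f_i$ eventually depend on disjoint sets of coordinates, and are then independent. By density, the action on $S$ is mixing of all orders.
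\end{proof}

\subsection{\bf Groups of exponent $p$, examples}

For totally disconnected groups of prime exponent, Theorem \ref{reduction} gives a purely algebraic criterion.

\begin{cor}\label{charp}
Let $\Gamma$ be torsion-free, nilpotent and of finite rank. Let $M$ be a countable $\F_p\Gamma$-module, $p$ prime. Then $M$ is mixing of all orders if and only if it is torsion-free over $\F_p[A]$ for every abelian subgroup $A$ of $\Gamma$.
\end{cor}

\begin{proof}
The ring $\F_p[A]$ is a commutative domain. A finitely generated torsion-free module over it embeds in a free module. A free module is induced from the trivial subgroup, so it is mixing of all orders by Lemma \ref{perm}.b. Sufficiency now follows from Theorem \ref{reduction}.

Conversely, suppose that $f=\sum c_aa\ne0$ annihilates $m\ne0$. Then $f^{p^n}m=\sum_aa^{p^n}(c_am)=0$ for all $n$. Since $A$ is torsion-free, this is a relation (\ref{rel}).
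\end{proof}

{\bf Examples.} Let $\Gamma=\langle x,y,z\rangle$ be the discrete Heisenberg group, with $z$ central and $yx=zxy$.

1) {\it The three-dot system.} Let $\Gamma$ act by left shifts on
$$X=\{\xi\in\F_2^{\,\Gamma}:\ \xi(\gamma)+\xi(\gamma x)+\xi(\gamma y)=0,\ \forall\gamma\in\Gamma\}.$$
This group is infinite, since it contains the lift of Ledrappier's system on $\Gamma/\langle z\rangle=\Z^2$. Its dual is $M=\F_2\Gamma/\F_2\Gamma f$, with $f=1+x+y$. The restriction of $\xi$ to a F\o{}lner set $F$ is determined by $o(|F|)$ coordinates, so the entropy is zero. We claim that the action is mixing of all orders.

Every abelian subgroup of $\Gamma$ lies in the kernel $N\simeq\Z^2$ of some surjective homomorphism $\phi:\Gamma\to\Z$. Grade $\F_2\Gamma$ by $\phi$. The degrees of $1,x,y$ are not all equal. Hence the highest or the lowest homogeneous component of $f$ is a single element of $\Gamma$, which is a unit.

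Let $a\in\F_2[N]$, $a\ne0$. Looking at highest or lowest components, we see that right multiplication by $f$ is injective on the graded module $\F_2\Gamma/a\F_2\Gamma$. So $au=vf$ implies $v=av'$, and then $u=v'f$, because $a$ is not a zero divisor. This says that $M$ is torsion-free over $\F_2[N]$, and Corollary \ref{charp} applies.

For $\Z^d$-actions on totally disconnected groups, by contrast, mixing of all orders is equivalent to completely positive entropy \cite{ScWa93}.

2) {\it A connected example with zero entropy.} Let $\Gamma$ act on $\Q(s)$ by
$$(xh)(s)=s\,h(s),\qquad(yh)(s)=(1+s)\,h(2s),\qquad zh=2h,$$
and let $M$ be the $\Z\Gamma$-submodule generated by the function 1. For $h\ne0$, consider the sum of the orders of $h$ at the points $-2^k$, $k\in\Z$. The element $z^cx^ay^b$ increases this sum by $b$. If it fixes $h$, then $b=0$, and then $a=c=0$. So $M$ is mixing, and it is mixing of all orders by Theorem \ref{main}.

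As a module over $\langle x,z\rangle$, $M$ is the increasing union of the cyclic modules generated by $y^{-k}1$. Each of them is isomorphic to $\Z[x^{\pm1},z^{\pm1}]/(z-2)$. This subgroup of infinite index thus acts with the finite entropy $\log2$ (see \cite{Sc95}), and $\Gamma$ acts with zero entropy.

\section{\bf Groups for which mixing does not imply multiple mixing}\label{fail}

Say that $\Gamma$ has {\it property} (R) if each of its mixing actions by automorphisms of a compact connected abelian group is mixing of all orders. Suppose that a subgroup of $\Gamma$ has a countable torsion-free module which is mixing but not mixing of order $r$. Then so does $\Gamma$: the induced module is mixing by Lemma \ref{perm}.b, and it contains the same relation (\ref{rel}).

\subsection{\bf Affine groups}

Let $B$ be a countable commutative domain, of any characteristic, and let $\lambda\in B^\times$ have infinite order. We denote by $B\rtimes\langle\lambda\rangle$ the group of the maps $b\mapsto\lambda^kb+v$, with $k\in\Z$ and $v\in B$.

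\begin{prop}\label{affine}
The group $B\rtimes\langle\lambda\rangle$ acts by automorphisms on the connected group $\T^B/\{\text{constants}\}$. This action is mixing, but not mixing of order 4.
\end{prop}

\begin{proof}
The dual module $M$ consists of the finite formal sums $\sum c_b[b]$, with $c_b\in\Z$ and $\sum c_b=0$. The support of a nonzero element has at least two points, and it is permuted by the stabilizer of that element. An affine map which fixes two points is the identity. So the stabilizer is finite, and $M$ is mixing.

Let $t$ be multiplication by $\lambda$, let $\tau_v$ be translation by $v$, and put $m=[1]-[0]$. Both $\tau_{\lambda^n}m-m$ and $\tau_1t^nm-t^nm$ are equal to $[1+\lambda^n]-[\lambda^n]-[1]+[0]$. Hence
$$\tau_{\lambda^n}m-m-\tau_1t^nm+t^nm=0,\qquad\forall n\ge1.$$
The sequence $(\tau_{\lambda^n},\,1,\,\tau_1t^n,\,t^n)$ is divergent. Indeed, the quotients within the first pair and within the second pair are the translations by $\pm\lambda^n$ and by $\pm\lambda^{-n}$. All the other quotients have linear part $\lambda^{\pm n}$.
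\end{proof}

Taking $B=\Z[\frac12]$ and $\lambda=2$ gives the Baumslag--Solitar group $BS(1,2)$. Taking $\lambda=\frac{3+\sqrt5}2$ and $B=\Z[\lambda]$ gives a polycyclic group $\Z^2\rtimes\Z$. In both cases every abelian subgroup acts with mixing of all orders, by Proposition \ref{abprop}. So Theorem \ref{reduction} also fails for these groups.

\subsection{\bf Two characterizations}

\begin{thm}\label{converse}
a) A countable torsion-free nilpotent group has property {\rm(R)} if and only if its rank is finite.

b) Let $\Gamma$ be finitely generated, with an abelian normal subgroup $A$ such that $\Gamma/A$ is nilpotent; for instance, let $\Gamma$ be metabelian. Then $\Gamma$ has property {\rm(R)} if and only if it is virtually nilpotent.

In both cases, when {\rm(R)} fails there is a mixing action on a compact connected abelian group which is not mixing of order 4.
\end{thm}

\begin{proof}
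The sufficiency is contained in Theorem \ref{main}.

a) Let $\Gamma$ have infinite rank, and let $A$ be a maximal abelian normal subgroup. It is its own centralizer, so $\Gamma/A$ embeds as a unipotent group in $GL(A\otimes\Q)$. If $A$ had finite rank, so would $\Gamma$.

Hence $\Gamma$ contains a free abelian group of countably infinite rank, that is, a copy of the multiplicative group $\Q_{>0}$. As in \cite{MiWa06}, its natural module $\Q$ is mixing, while $(n+1)\cdot1-n\cdot1-1\cdot1=0$ shows that it is not mixing of order 3. It is therefore not mixing of order 4 either.

b) By Proposition \ref{affine}, it is enough to prove that $\Gamma$ is virtually nilpotent if it has no subgroup of the form $B\rtimes\langle\lambda\rangle$.

Let $g\in\Gamma$ and $a\in A$. View $A$ as a $\Z[t^{\pm1}]$-module, with $t$ acting as conjugation by $g$. Let $\mathfrak p$ be an associated prime of the cyclic module generated by $a$. Then $A$ contains a submodule isomorphic to the domain $B=\Z[t^{\pm1}]/\mathfrak p$. If $t$ had infinite order in $B$, this submodule and $g$ would generate a group $B\rtimes\langle t\rangle$, which is excluded.

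So each of the finitely many associated primes contains some $t^k-1$ with $k\ge1$. Their intersection is the radical of the annihilator of $a$. Consequently
\begin{equation}\label{quasi}
(t^k-1)^\ell a=0\quad\text{for some }k,\ell\ge1.
\end{equation}
In particular, the conjugates of $a$ by the powers of $g$ generate a finitely generated group.

The group $\Gamma/A$ is finitely presented, so $A$ is generated by the conjugates of finitely many elements. Moreover there are $g_1,\dots,g_s\in\Gamma$ such that every element of $\Gamma/A$ can be written $g_1^{n_1}\cdots g_s^{n_s}$. Applying the previous observation to $g_s,\dots,g_1$ in turn, we find that $A$ is a finitely generated abelian group.

Let $T$ be its torsion subgroup and $\bar A=A/T$. Let $\Gamma_0\supset A$ be the subgroup of finite index of $\Gamma$ which acts trivially on $T$ and on $\bar A/3\bar A$. By (\ref{quasi}), the eigenvalues $\zeta$ of an element of $\Gamma_0$ on $\bar A$ are roots of unity. Since $(\zeta-1)/3$ is an algebraic integer, they are equal to 1. By Kolchin's theorem on unipotent groups, $A$ then has a finite $\Gamma_0$-invariant series with trivial action on the factors. As $\Gamma_0/A$ is nilpotent, so is $\Gamma_0$.
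\end{proof}

\begin{rem}
Theorem \ref{converse} does not classify all polycyclic groups. The extension of the Heisenberg group by a hyperbolic automorphism is not in $\mathcal N$, and it contains no group $B\rtimes\langle\lambda\rangle$. We do not know whether it has property (R).
\end{rem}

\section{\bf Application to the central limit theorem}\label{clt}

In this section, $\Gamma\in\mathcal N$ acts by automorphisms on a compact connected abelian group $X$, with dual $M$, and the action is mixing. Let $\kappa$ be the index of a torsion-free subgroup of finite index. Every finite subgroup of $\Gamma$ has order at most $\kappa$.

As in \cite{CoCo17}, we consider the space $AC_0(X)$ of real functions of mean zero with $\|f\|_c:=\sum_{m\in M}|\hat f(m)|<\infty$. For nonzero $m,m'$, the equation $gm=m'$ has at most $\kappa$ solutions $g$. Hence
\begin{equation}\label{summable}
\sum_{g\in\Gamma}|\langle f,gf\rangle|\le\kappa\,\|f\|_c^2 .
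\end{equation}

\subsection{\bf Summation sequences}

We write $c(\cdot,\dots,\cdot)$ for the joint cumulant (see the appendix).

\begin{lem}\label{finite}
Let $f$ be a trigonometric polynomial and $r\ge2$. Then $c(f,g_2f,\dots,g_rf)=0$ for all but finitely many $(g_2,\dots,g_r)\in\Gamma^{r-1}$.
\end{lem}

\begin{proof}
Otherwise, take a sequence of distinct tuples $(g_{1,n}=1,g_{2,n},\dots,g_{r,n})$ with nonzero cumulant. It defines elements $g_1=1,g_2,\dots,g_r$ of $\st\Gamma$, which are not all in $\Gamma$. Put $I_0=\{i:g_i\in\Gamma\}$.

Let $I\subset\{1,\dots,r\}$, and let the $m_i$ be frequencies of $f$. By Theorem \ref{main} and Lemma \ref{crit}, the sum $\sum_{i\in I}g_im_i$ vanishes if and only if its parts over $I\cap I_0$ and over $I\setminus I_0$ both vanish. There are finitely many choices of $I$ and of the $m_i$. So, for almost all $n$, the same equivalences hold with $g_{i,n}$ in place of $g_i$.

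For such $n$, expanding in characters shows that $\int\prod_{i\in I}g_{i,n}f\,d\mu$ is the product of the corresponding integrals over $I\cap I_0$ and $I\setminus I_0$, for every $I$. The cumulant is then zero by (C2), a contradiction.
\end{proof}

\begin{thm}\label{cltthm}
Let $R_n:\Gamma\to\R^+$ be nonzero functions with finite support. Suppose that $\|R_n\|_\infty=o(\|R_n\|_2)$, and that the limit
$$\rho(g)=\lim_n\|R_n\|_2^{-2}\sum_\gamma R_n(\gamma)R_n(\gamma g)$$
exists for every $g\in\Gamma$. Then, for $f\in AC_0(X)$, we have in distribution
$$S_nf:=\|R_n\|_2^{-1}\sum_\gamma R_n(\gamma)\,\gamma f\ \longrightarrow\ N(0,\sigma^2(f)),\qquad\sigma^2(f)=\sum_g\rho(g)\langle f,gf\rangle ,$$
where $N(0,0)=\delta_0$.
\end{thm}

\begin{proof}
The ratios defining $\rho(g)$ lie in $[0,1]$. By (\ref{summable}), $\|S_nf\|_2^2\le\kappa\|f\|_c^2$ and $\|S_nf\|_2^2\to\sigma^2(f)$.

Let $f$ be a trigonometric polynomial and $r\ge3$. By multilinearity, invariance of $\mu$ and Lemma \ref{finite}, the cumulant of order $r$ of $S_nf$ is a fixed finite linear combination of terms
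$$\|R_n\|_2^{-r}\sum_\gamma R_n(\gamma)R_n(\gamma g_2)\cdots R_n(\gamma g_r).$$
By the Cauchy--Schwarz inequality, each term is at most $(\|R_n\|_\infty/\|R_n\|_2)^{r-2}$, which tends to 0. The convergence follows from (C3).

For a general $f$, take real trigonometric polynomials $f_k$ of mean zero with $\|f-f_k\|_c\to0$. Then $\sup_n\|S_nf-S_nf_k\|_2\to0$, and so $\sigma(f_k)\to\sigma(f)$. The result follows by letting $k\to\infty$.
\end{proof}

\subsection{\bf F\o{}lner sets and random walks}

\begin{cor}
Let $\Gamma$ be infinite and $f\in AC_0(X)$.

a) Let $F_n\subset\Gamma$ be finite sets with $|F_ng\cap F_n|/|F_n|\to1$ for all $g$. Then $|F_n|^{-1/2}\sum_{\gamma\in F_n}\gamma f$ converges in distribution to $N\bigl(0,\sum_g\langle f,gf\rangle\bigr)$.

b) Let $W_0=1$, $W_k=Y_1\cdots Y_k$, be a transient random walk on $\Gamma$ with i.i.d.\ steps. Put
$$\mathcal G(g)=1_{g=1}+\sum_{k\ge1}\bigl(\PP(W_k=g)+\PP(W_k=g^{-1})\bigr).$$
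For almost every trajectory, $n^{-1/2}\sum_{k<n}W_kf$ converges in distribution, with respect to $\mu$, to $N\bigl(0,\sum_g\mathcal G(g)\langle f,gf\rangle\bigr)$.
\end{cor}

\begin{proof}
a) Apply Theorem \ref{cltthm} to $R_n=1_{F_n}$. Here $|F_n|\to\infty$ and $\rho=1$.

b) Take $R_n(\gamma)=\#\{k<n:W_k=\gamma\}$. Let $\theta$ be the shift on the sequence of steps, and let $\nu_g=\#\{k\ge1:W_k=g\}$. By transience, $\nu_g$ is integrable and $\nu_1$ has a geometric law.

The number of pairs $0\le k<l<n$ with $W_k^{-1}W_l=g$ is at most $\sum_{k<n}\nu_g\circ\theta^k$. For each $K$, it is at least $\sum_{k<n-K}\nu_g^K\circ\theta^k$, where $\nu_g^K$ counts only the visits up to time $K$. By the ergodic theorem, this number divided by $n$ tends a.s.\ to $\E\nu_g$. Adding the pairs with $k\ge l$, we get a.s.
$$n^{-1}\sum_\gamma R_n(\gamma)R_n(\gamma g)\to\mathcal G(g),\qquad\forall g\in\Gamma.$$
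Finally $\|R_n\|_\infty\le1+\max_{k<n}\nu_1\circ\theta^k=o(\sqrt n)$ a.s., since $\nu_1$ is square integrable. Theorem \ref{cltthm} applies, with $\|R_n\|_2^2\sim\mathcal G(1)\,n$ and $\rho=\mathcal G/\mathcal G(1)$.
\end{proof}

\section{\bf Appendix: moments and cumulants}

For bounded random variables $\xi_1,\dots,\xi_r$, the joint cumulant $c(\xi_1,\dots,\xi_r)$ is the coefficient of $t_1\cdots t_r$ in $\log\E\exp(\sum t_i\xi_i)$. The cumulant of order $r$ of $\xi$ is $c(\xi,\dots,\xi)$. We have used the following classical facts.

(C1) The joint cumulant is multilinear. It is a polynomial in the moments $m(I)=\E\prod_{i\in I}\xi_i$, $I\subset\{1,\dots,r\}$, where $m(\emptyset)=1$.

(C2) Let $I_0$ be a nonempty proper subset of $\{1,\dots,r\}$. If $m(I)=m(I\cap I_0)\,m(I\setminus I_0)$ for all $I$, the joint cumulant vanishes. Indeed, by (C1) we may then assume that the variables with index in $I_0$ are independent of the others. The logarithm splits into two terms, neither of which involves all the $t_i$.

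(C3) (Fr\'echet--Shohat \cite{FrSh31}.) Let $\xi_n$ be centered bounded real random variables whose variances tend to $\sigma^2$. If, for each $r\ge3$, their cumulants of order $r$ tend to 0, then $\xi_n$ converges in distribution to $N(0,\sigma^2)$.

\end{document}
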